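\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sL}{\mathscr{L}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Optimal Orders of Time Discretization for Degenerate Stochastic Control Problems with Smooth Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stochastic control problems whose diffusion coefficient depends on the state and the control and may degenerate arbitrarily. The data are $C^{1,1}$ in the state and Lipschitz in time, and nothing is assumed about the value functions. We prove that holding the control constant on intervals of length $h$ changes the value by $O(h\log^4(1/h))$, uniformly in the initial state, and that the semi-Lagrangian scheme has error $O(h^{1/2}\log^4(1/h))$. Both powers of $h$ are optimal, even for infinitely differentiable data. The proof averages a shaken value function against an adapted Gaussian kernel. The kernel follows the linearized flow of a controlled trajectory and is widened only in directions in which the control produces noise. Jakobsen, Picarelli and Reisinger [Electron.\ Commun.\ Probab.\ 24 (2019)] obtained order $1/4$ for both approximations, and order one for piecewise constant controls under a smoothness hypothesis on the discrete value function which fails in general.
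\end{abstract}

\section{Introduction}

The loss incurred by updating a control only at discrete times was estimated for general degenerate diffusions by Krylov \cite{Kry99}, who proved that it is of order at least $1/6$ in the time step. Jakobsen, Picarelli and Reisinger \cite{JPR} raised the order to $1/4$. They also identified order one as the maximal rate, and proved it on the condition that the value function of the discretized problem is smooth. As they point out, that function is typically only Lipschitz continuous, even for a nondegenerate diffusion. To our knowledge, it has remained open whether order one follows from regularity of the data alone. The present paper shows that it does, up to a logarithmic factor and with no nondegeneracy of any kind.

Let $W$ be an $m$-dimensional Wiener process with its augmented filtration, let $T\in(0,\infty)$, and let $\cU$ be the set of progressively measurable processes with values in a compact metric space $U$. For $\theta\in\cU$, the state $X=X^{t,x;\theta}$ in $\bR^d$ solves
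\begin{equation}\label{state}
dX_s=\beta(s,X_s,\theta_s)\,ds+\sigma(s,X_s,\theta_s)\,dW_s,\qquad X_t=x,
\end{equation}
and the value function is
\begin{equation}\label{value}
V(t,x)=\inf_{\theta\in\cU}E\left[\int_t^Tf(s,X_s,\theta_s)\,ds+G(X_T)\right].
\end{equation}
For $h\le1$ with $T/h\in\bN$, put $\Pi_h=\{0,h,\dots,T\}$. For $t\in\Pi_h$, let $V_h(t,x)$ be the infimum in \eqref{value} over the controls which are constant on every interval $[jh,(j+1)h)$. Discretizing the state equation as well leads to the semi-Lagrangian scheme \cite{CF,Menaldi}, in which $\widehat V_h(T,\cdot)=G$ and
\begin{equation}\label{scheme}
\widehat V_h(t,x)=\inf_{v\in U}\left\{hf(t,x,v)+E\,\widehat V_h\bigl(t+h,\,x+h\beta(t,x,v)+\sqrt h\,\sigma(t,x,v)\zeta\bigr)\right\}.
\end{equation}
Here $\zeta$ is, for instance, a vector of $m$ independent random signs.

The main obstacle is that $V$, $V_h$ and $\widehat V_h$ may have concave kinks however smooth the data are. Krylov's method of shaking the coefficients and mollifying at scale $\varepsilon$ \cite{Kry99,Kry00} changes the value by $O(\varepsilon)$ and leaves a truncation error $O(h\varepsilon^{-3})$, whence the order $1/4$. A better truncation estimate is not enough to reach order one. An isotropic mollifier has to be at least as wide as a Brownian increment, and at a kink it then moves the value by an amount of order $\sqrt h$.

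Degeneracy cannot be excluded in applications. It occurs whenever the controller can switch off the noise, as an investor does by holding no risky asset. It also occurs whenever one coordinate of the state is a time integral of the others, as for an Asian option under uncertain volatility.

We prove that, for data which are $C^{1,1}$ in $x$ and Lipschitz in $t$,
\[
0\le V_h-V\le Ch\log^4(e/h),\qquad |\widehat V_h-V|\le C\sqrt h\,\log^4(e/h)
\]
uniformly on $\Pi_h\times\bR^d$ (Theorems~\ref{thm-policy} and~\ref{thm-scheme}). For $C^{1,\alpha}$ data the orders are $(1+\alpha)/2$ and $(1+\alpha)/4$, again up to logarithms (Corollary~\ref{cor-holder}). The powers $1$, $1/2$ and $(1+\alpha)/2$ cannot be improved (Proposition~\ref{prop-sharp}). We do not know whether a logarithmic factor is necessary.

Our starting point is the recent comparison proof of Qiu \cite[Section~5]{Qiu26} for Hamilton--Jacobi--Bellman equations with random coefficients, a paper which does not consider discretization. Its comparison functions are adapted random fields. Some are centered on a controlled trajectory. Others are mollified shaken values, which are analyzed by freezing the coefficients at a reference point, so that all nearby states move by one random translation until the construction is restarted. We combine these two constructions and freeze the first-order Taylor polynomials of the coefficients along the trajectory. Nearby states then move by one random affine map, which sends Gaussian kernels to Gaussian kernels, and shaking by $\eta$ pays for a kernel of radius $\sqrt\eta$.

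Since the kernel is adapted, its shape may depend on the past. We start from a kernel of width $\eta$ and widen it along the current diffusion directions whenever it is too thin there. A widening costs only $O(\eta)$, even at a kink, because the discrete controller can produce the same noise by holding the current action for a short time. It also doubles a determinant, so only logarithmically many widenings occur. This way of counting is borrowed from the analysis of linear bandits \cite{APS}. Finally, an Euler--Maclaurin expansion converts the dynamic programming inequality over a step of length $h$ into an infinitesimal one, with a negligible truncation error.

Analytic error bounds for monotone schemes were developed in \cite{BJ02,BJ07,DJ,Kry00}; for \eqref{scheme} they give order $1/4$. Sharper finite difference estimates for constant coefficients are found in \cite{DK}. For Gauss--Hermite increments, Picarelli and Reisinger \cite{PR} obtained orders close to $1/2$ for one side of the error and $1/4$ for the other. Mean field problems are treated in \cite{RSTZ}, whose review of the literature also reports order $1/3$ for piecewise constant controls under semiconvex and semiconcave data. The order $1/4$ is still the one used in recent numerical analysis \cite{BCSW}. Order one is known without noise \cite{Sandberg}, and for the Euler scheme with smooth data and no control \cite{TT}. Proposition~\ref{prop-sharp} shows that the latter result does not extend to control problems.

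Section~2 fixes the assumptions and the parameters of the proof. Section~3 collects properties of the discrete value functions. Section~4 constructs the comparison fields and proves a one-step inequality for them. Section~5 carries these fields along a controlled trajectory, derives the error estimates and discusses their optimality. Appendix~A recalls the Euler--Maclaurin formula.

\section{Preliminaries}

We write $|\cdot|$ for Euclidean and Frobenius norms, $A'$ for the transpose of $A$, and $D$ for differentiation in $x$. The columns of $\sigma$ are $\sigma^1,\dots,\sigma^m$, and $a=\sigma\sigma'$. Symmetric matrices are ordered as quadratic forms. Unless otherwise stated, we work under the following assumption.

\medskip
\noindent$(\cA1)$ (i) The functions $\beta,\sigma,f,G$ are continuous, and differentiable in $x$. There is $L\ge1$ such that $|\varphi|\le L$ and $|D\varphi|\le L$ for $\varphi=\beta,\sigma,f$, and $|DG|\le L$.

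(ii) There is $M\ge L$ such that $DG$ is $M$-Lipschitz and, for $\varphi=\beta,\sigma,f$,
\[
|\varphi(t,x,v)-\varphi(s,x,v)|\le M|t-s|,\qquad |D\varphi(t,x,v)-D\varphi(t,y,v)|\le M|x-y|.
\]

(iii) The coordinates of $\zeta=(\zeta^1,\dots,\zeta^m)'$ are independent, identically distributed, bounded and symmetric, with variance one.
\medskip

Constants $C$ depend only on $d,m,L,T$ and the law of $\zeta$. In particular, they do not depend on $M$. We extend $\varphi=\beta,\sigma,f$ to all $t\in\bR$ by setting $\varphi(t,\cdot)=\varphi(T,\cdot)$ for $t\ge T$ and $\varphi(t,\cdot)=(1+t)^+\varphi(0,\cdot)$ for $t\le0$. This preserves $(\cA1)$.

Two known results will be used.

\begin{lem}\label{lem-known}
\begin{enumerate}
\item[(i)] For $(t,x)\in\Pi_h\times\bR^d$, we have $\widehat V_{h/i}(t,x)\to V(t,x)$ as $i\to\infty$.
\item[(ii)] Let $\zeta_1,\dots,\zeta_n$ be independent copies of $\zeta$ and let $\tau>0$. There is a coupling for which $E\bigl|\sqrt\tau\sum_{j\le n}\zeta_j-W_{n\tau}\bigr|\le C\sqrt\tau$.
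\end{enumerate}
\end{lem}

For (i), see \cite[Theorem~5.7]{Kry99} or \cite[Section~3.2]{JPR}. Assertion (ii) is Esseen's $L^1$ bound in the central limit theorem, applied to each coordinate; see \cite{Goldstein}.

The two approximations will be treated together. A \emph{step} of length $\tau$ from $(s,y)$ with action $v\in U$ consists of a random endpoint $Y$ and a random cost $c$. The \emph{exact step} is
\[
Y=X^{s,y;v}_{s+\tau},\qquad c=\int_s^{s+\tau}f(r,X_r^{s,y;v},v)\,dr,
\]
and the \emph{Euler step} is
\[
Y=y+\tau\beta(s,y,v)+\sqrt\tau\,\sigma(s,y,v)\zeta,\qquad c=\tau f(s,y,v).
\]
Successive steps are driven by independent copies of $(W_r)_{0\le r\le\tau}$ or of $\zeta$.

Fix $h$ and put $N=\lceil4d\log(1/h)\rceil$. We consider two cases.
\begin{itemize}
\item[] \textbf{Case I.} The steps are exact, $\tau=h$, and $\rho=KN^2h$. The integer $K=K(d,m,L)\ge1$ is chosen in Lemma~\ref{lem-exact}.
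\item[] \textbf{Case II.} The steps are Euler steps, $\tau=h/i$ for some $i\in\bN$, and $\rho=h\lceil N^2h^{-1/2}\rceil$.
\end{itemize}
In both cases set $\eta=9L^2N\rho$. All three value functions differ from $G$ by at most $C$, so it suffices to prove the error estimates for $h\le h_0$, where $h_0>0$ has the same dependence as $C$. We take $h_0$ as small as needed. Then
\begin{equation}\label{param}
\rho/\tau\in\bN,\qquad N^2h\le\rho\le\eta\le\tfrac29,\qquad e^{-N}\le h^4.
\end{equation}

\section{Some properties of the discrete value functions}

Since we shall average in time, we need a discrete value for every starting time. Define $u$ on $\bR\times\bR^d$ recursively by
\begin{equation}\label{def-u}
u(s,y)=
\begin{cases}
G(y)+4L^2M(s-T),&s\ge T,\\
\inf_{v\in U}E[c+u(s+\tau,Y)],&s<T.
\end{cases}
\end{equation}
By discrete-time dynamic programming, on $\Pi_h\times\bR^d$ we have $u=V_h$ in Case I and $u=\widehat V_\tau$ in Case II.

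\begin{prop}\label{prop-u}
The function $u$ is Borel measurable and has the following properties.
\begin{enumerate}
\item[(i)] For every step from any $(s,y)\in\bR\times\bR^d$, we have $u(s,y)\le E[c+u(s+\tau,Y)]$.
\item[(ii)] $|u(s,y)-u(t,x)|\le C|y-x|+CM(|s-t|+\tau)$.
\item[(iii)] For each $(t,x)$ there is $p\in\bR^d$ with $|p|\le C$ such that
\[
u(t,y)\le u(t,x)+p\cdot(y-x)+CM|y-x|^2,\qquad y\in\bR^d.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Every step satisfies $|c|\le L\tau$, $|E(Y-y)|\le L\tau$ and $E|Y-y|^2\le4L^2\tau$. Taylor's formula gives
\begin{equation}\label{one-step-G}
|E[c+G(Y)]-G(y)|\le4L^2M\tau.
\end{equation}
This proves (i) for $s\ge T$. For $s<T$ it holds by definition.

Let $t\ge-2$ and $n=n(t)=\lceil(T-t)^+/\tau\rceil$. Then $u(t,x)$ is the infimum, over sequences of actions adapted to the driving noises, of
\[
J(t,x)=E\Big[\sum_{j<n}c_j+G(X^{t,x}_{n\tau})\Big]+4L^2M(t+n\tau-T).
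\]
Here $c_j$ are the successive costs, and the state $X^{t,x}$ is indexed by elapsed time. Fix the sequence of actions, and let $\Gamma$ solve the state equation linearized along $X^{t,x}$, with $\Gamma_0=I$. At elapsed times up to $T+3$, Gronwall's inequality in its continuous or discrete form gives
\begin{gather*}
E|\Gamma|^2\le C,\qquad E|X^{t,y}-X^{t,x}|^4\le C|y-x|^4,\qquad E|X^{s,x}-X^{t,x}|^2\le CM^2|s-t|^2,\\
E|X^{t,y}-X^{t,x}-\Gamma(y-x)|^2\le CM^2|y-x|^4.
\end{gather*}
For the last bound, note that the difference solves the linearized equation with source terms bounded by $M|X^{t,y}-X^{t,x}|^2$. Consequently, $|DJ|\le C$ and
\[
|J(t,y)-J(t,x)-DJ(t,x)\cdot(y-x)|\le CM|y-x|^2.
\]
This gives the spatial part of (ii). It also gives (iii), with $p$ a limit point of the gradients along a minimizing sequence.

For $s,t\ge-2$, the numbers $n(s)$ and $n(t)$ differ by at most $1+|s-t|/\tau$. We compare the common steps by the bound on $X^{s,x}-X^{t,x}$ and apply \eqref{one-step-G} to each remaining step. This proves the temporal part of (ii). It also shows that $u$ is continuous on each time interval on which $n(\cdot)$ is constant. Finally, $u(t,\cdot)=u(t+\tau,\cdot)$ for $t\le-2$, since the coefficients vanish before time $-1$. Hence the assertions hold for all times.
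\end{proof}

The next lemma says that Gaussian noise of variance $\rho$ along the columns of $\sigma$ lowers $u$ by $O(\rho)$. For other directions, Lipschitz continuity gives only $O(\sqrt\rho)$.

\begin{lem}[Noise in the diffusion directions]\label{lem-noise}
For all $(t,x),(s,y)\in\bR\times\bR^d$ and $v\in U$,
\[
u(s,y)\le E\,u\bigl(s,y+\sigma(t,x,v)W_\rho\bigr)+CM\bigl(\rho+|s-t|+|y-x|^2\bigr).
\]
\end{lem}

\begin{proof}
Make $\rho/\tau$ steps from $(s,y)$ with action $v$, and call the endpoint $Y^*$. By Proposition~\ref{prop-u}(i) and (ii),
\[
u(s,y)\le L\rho+E\,u(s+\rho,Y^*)\le E\,u(s,Y^*)+CM\rho.
\]
Let $B$ be the total driving noise, namely $W_\rho$ in Case I and $\sqrt\tau\sum_{j\le\rho/\tau}\zeta_j$ in Case II. During these steps the state stays within $C\sqrt\rho$ of $y$ in $L^2$. The martingale isometry therefore gives
\[
E|Y^*-y-\sigma(t,x,v)B|\le L\rho+C\sqrt\rho\,\bigl(\sqrt\rho+|y-x|+M|s-t|+M\rho\bigr).
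\]
The right-hand side is at most $CM(\rho+|s-t|+|y-x|^2)$. In Case II, Lemma~\ref{lem-known}(ii) replaces $B$ by $W_\rho$ with an error $C\sqrt\tau\le C\rho$. The claim follows because $u(s,\cdot)$ is $C$-Lipschitz.
\end{proof}

\section{Auxiliary comparison fields}

\subsection{Shaking to affine coefficients}

We shake the state by means of the sup-convolution (see \cite{LL})
\begin{equation}\label{def-w}
w(s,z)=\sup_{y\in\bR^d}\left\{u(s,y)-\frac{|y-z|^2}{M\eta}\right\}.
\end{equation}
Since $u(s,\cdot)$ is $C$-Lipschitz, $w$ is Borel measurable, the supremum is attained at a point with $|y-z|\le CM\eta$, and
\begin{equation}\label{w-u}
u\le w\le u+CM\eta.
\end{equation}

Fix a \emph{base point} $(t,x,v)\in[0,T]\times\bR^d\times U$. For $\varphi=\beta,\sigma,f$, put
\[
\bar\varphi(z)=\varphi(t,x,v)+D\varphi(t,x,v)(z-x).
\]
Let $Z^z$ solve $dZ_r=\bar\beta(Z_r)\,dr+\bar\sigma(Z_r)\,dW_r$ with $Z_0=z$. For a function $\psi$ of $(s,z)$, define
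\begin{align*}
\cE_r\psi(s,z)&=E\,\psi(s+r,Z_r^z),\\
\cS_r\psi(s,z)&=E\,\psi\bigl(s+r,\,z+r\bar\beta(z)+\sqrt r\,\bar\sigma(z)\zeta\bigr),\\
\sL\psi&=\partial_s\psi+\bar\beta\cdot D\psi+\tfrac12\tr(\bar\sigma\bar\sigma'D^2\psi).
\end{align*}
These operators depend on the base point, whereas $w$ does not.

\begin{lem}\label{lem-shake}
Let $(s,z)\in\bR\times\bR^d$ and $b=\eta+|s-t|+|z-x|^2$. In Case I,
\[
w(s,z)\le\tau\bar f(z)+\cE_\tau w(s,z)+C\tau Mb^2/\eta.
\]
In Case II the same inequality holds with $\cS_\tau$ in place of $\cE_\tau$.
\end{lem}

\begin{proof}
Let $y$ be a maximizer in \eqref{def-w}, so that $|y-z|\le CMb$. Let $(Y,c)$ be the step from $(s,y)$ with action $v$. Let $Z$ be the endpoint of the step of the same type from $z$, with coefficients $\bar\beta,\bar\sigma$ and the same noise. We claim that
\begin{equation}\label{couple}
E|Y-Z|^2\le|y-z|^2+C\tau M^2b^2,\qquad Ec\le\tau\bar f(z)+C\tau Mb.
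\end{equation}
By $(\cA1)$, for $\varphi=\beta,\sigma,f$ and all $r,y_1,z_1$,
\begin{equation}\label{taylor}
|\varphi(r,y_1,v)-\bar\varphi(z_1)|\le L|y_1-z_1|+M\bigl(|r-t|+|z_1-x|^2\bigr).
\end{equation}
In Case II, the claim follows from \eqref{taylor} and the identity
\[
E|Y-Z|^2=\bigl|y-z+\tau\bigl(\beta(s,y,v)-\bar\beta(z)\bigr)\bigr|^2+\tau|\sigma(s,y,v)-\bar\sigma(z)|^2.
\]
In Case I, let $Y_r,Z_r$ be the two states at elapsed time $r\le\tau$. We have $E|Z_r-x|^4\le C(|z-x|^4+\tau^2)\le Cb^2$. By It\^o's formula and \eqref{taylor},
\[
\frac{d}{dr}E|Y_r-Z_r|^2\le CE|Y_r-Z_r|^2+CM^2b^2.
\]
This gives the first bound in \eqref{couple} at every $r\le\tau$. The second follows from \eqref{taylor} and $|E\bar f(Z_r)-\bar f(z)|\le C\tau(1+|z-x|)\le Cb$.

Proposition~\ref{prop-u}(i) and the definition of $w(s+\tau,Z)$ now give
\[
w(s,z)=u(s,y)-\frac{|y-z|^2}{M\eta}\le E[c+w(s+\tau,Z)]+\frac{E|Y-Z|^2-|y-z|^2}{M\eta}.
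\]
It remains to insert \eqref{couple} and use $b\le b^2/\eta$.
\end{proof}

\subsection{Gaussian averages}

Let $\gamma$ be the standard Gaussian density in the variable $\xi=(\xi_0,\tilde\xi)\in\bR\times\bR^d$. Given $(t,x)$ and a positive definite matrix $\Lambda$, we regard functions of $(s,z)$ as functions of $\xi$ through
\begin{equation}\label{coord}
s=t+\eta\xi_0,\qquad z=x+\Lambda^{1/2}\tilde\xi.
\end{equation}
Integrals without a differential are with respect to $d\xi$. The comparison field $q$ and its \emph{gap} $g$ are
\[
q(t,x,\Lambda)=\int w\gamma,\qquad g(t,x,\Lambda)=w(t,x)-q(t,x,\Lambda).
\]
Suppose that $\Lambda\le\eta I$. With $p$ from Proposition~\ref{prop-u}(iii), put
\[
\psi_0(s,z)=w(t,x)+p\cdot(z-x)-w(s,z).
\]
Proposition~\ref{prop-u} and \eqref{w-u} give
\begin{equation}\label{psi}
\int\psi_0\gamma=g,\qquad \psi_0\ge-CM\eta(1+|\xi|^2),\qquad |\psi_0|+|w-w(t,x)|\le CM(1+|\xi|).
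\end{equation}
Moreover, the error term in Lemma~\ref{lem-shake} is at most $C\tau M\eta(1+|\xi|^4)$.

\begin{lem}\label{lem-gap}
There is a constant $C_0$ such that, for every base point $(t,x,v)$ and every positive definite $\Lambda\le\eta I$,
\begin{enumerate}
\item[(i)] $g(t,x,\Lambda)\ge-C_0M\eta$;
\item[(ii)] $g(t,x,\eta^2I)\le C_0M\eta$;
\item[(iii)] $g\bigl(t,x,\Lambda+\rho a(t,x,v)\bigr)\le g(t,x,\Lambda)+C_0M\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from \eqref{psi}, and (ii) from Proposition~\ref{prop-u}(ii) and \eqref{w-u}. For (iii), integrate the inequality of Lemma~\ref{lem-noise} against $\gamma$ in the coordinates \eqref{coord}. Then use \eqref{w-u} and the fact that $\sigma(t,x,v)W_\rho$ has covariance $\rho a(t,x,v)$.
\end{proof}

\begin{defn}\label{def-adm}
A symmetric matrix $\Lambda$ is \emph{admissible} at $(t,x,v)$ if
\[
\tfrac14\eta^2I\le\Lambda\le\eta I,\qquad \rho\,\tr\bigl(\Lambda^{-1}a(t,x,v)\bigr)\le d.
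\]
\end{defn}

Let $\Lambda$ be admissible, and consider the affine vector fields
\[
A_0(\xi)=\rho\bigl(\eta^{-1},\Lambda^{-1/2}\bar\beta(z)\bigr),\qquad A_i(\xi)=\sqrt\rho\,\bigl(0,\Lambda^{-1/2}\bar\sigma^i(z)\bigr),\quad1\le i\le m.
\]
Their coefficients are bounded in terms of $d,m,L$. Indeed, the constant term of $A_i$, $i\ge1$, has norm at most $\sqrt d$. The other coefficients are bounded because $\rho\le\eta\le1$ and the operator norms of $\Lambda^{-1/2}$ and $\Lambda^{1/2}$ are at most $2/\eta$ and $\sqrt\eta$. In the coordinates \eqref{coord},
\begin{equation}\label{normalized}
\begin{aligned}
\rho\sL\psi&=A_0\cdot D_\xi\psi+\tfrac12\sum_{i=1}^mA_i'(D^2_\xi\psi)A_i,\\
\cS_{\rho r^2}\psi(\xi)&=E\,\psi\Big(\xi+r\sum_{i=1}^m\zeta^iA_i(\xi)+r^2A_0(\xi)\Big).
\end{aligned}
\end{equation}
Let $\sL^*$ be the formal adjoint of $\sL$. For a Borel function $\psi$ of linear growth, put
\[
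\cI(\psi)=\int\psi\,\sL^*\gamma.
\]
We also set $R=10\sqrt N$.

\subsection{The one-step inequality}

\begin{lem}[From an exact step to the generator]\label{lem-exact}
There is $K=K(d,m,L)$ such that in Case I, for every $\Lambda$ admissible at $(t,x,v)$,
\[
\cI(w)+f(t,x,v)\ge-CM\eta.
\]
\end{lem}

\begin{proof}
\textbf{Step 1. A weight which is nonnegative on a large ball.}
For a polynomial $P$ in $\xi$, define $\cD P$ by $h\sL^*(P\gamma)=(\cD P)\gamma$. By \eqref{normalized}, $(\rho/h)\cD$ is a linear combination, with bounded coefficients, of products of at most four operators of the form $\xi_l$ or $\partial/\partial\xi_l$.

For $P=\sum_\mu c_\mu\xi^\mu$, put $\|P\|=\sum_\mu|c_\mu|R^{|\mu|}$. Multiplication by $\xi_l$ has norm $R$. On polynomials of degree at most $R^2$, differentiation has norm at most $R$. The polynomial $P_j=\cD^j1$ has degree at most $4j$, and $4N+4\le R^2$. Hence
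\[
\|P_j\|\le(C_1R^4h/\rho)^j=(10^4C_1/K)^j,\qquad0\le j\le N+1,
\]
with $C_1=C_1(d,m,L)$. Choose $K\ge10^4e^2C_1$. For the same $j$ we obtain
\begin{equation}\label{Pj}
|P_j(\xi)|\le e^{-2j}\bigl(1\vee|\xi|/R\bigr)^{4N+4}\le e^{-2j}e^{|\xi|^2/25}.
\end{equation}
Let $B_j$ be the Bernoulli polynomials, and put
\[
P=\sum_{j=0}^N\frac{B_j(0)}{j!}P_j.
\]
The term $j=0$ equals one, and $|B_j(0)|\le j!$. Thus \eqref{Pj} gives
\begin{equation}\label{P-bounds}
0\le P\le2\ \text{ on }\{|\xi|\le R\},\qquad |P|\le2e^{|\xi|^2/25}\ \text{ on }\bR^{1+d}.
\end{equation}

\textbf{Step 2. Expansion.}
Let $\psi=w-w(t,x)$ and $\Psi_j(r)=\int(\cE_{rh}\psi)P_j\gamma$ for $0\le r\le1$ and $j\ge0$. We claim that
\begin{equation}\label{Psi-derivative}
\Psi_j(r)=\Psi_j(0)+\int_0^r\Psi_{j+1}(r_1)\,dr_1.
\end{equation}
If $\psi$ is replaced by a mollification, this follows from the backward Kolmogorov equation and integration by parts. The mollifications converge almost everywhere and have a common linear growth bound. Almost surely, $z\mapsto Z_r^z$ is an invertible affine map, so it preserves Lebesgue null sets. Dominated convergence proves \eqref{Psi-derivative}.

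Thus $\Psi_0$ is smooth, $\Psi_0^{(j)}=\Psi_j$, and $\Psi_1(0)=h\cI(w)$. Since $|\cE_{rh}\psi|\le CM(1+|\xi|)$, the bound \eqref{Pj} gives $|\Psi_{N+1}|\le CMe^{-2N}$. Lemma~\ref{lem-EM} therefore yields
\begin{equation}\label{expansion}
\left|h\cI(w)-\int(\cE_hw-w)P\gamma\right|\le CMe^{-2N}.
\end{equation}

\textbf{Step 3. The sign.}
Put $H=\cE_hw-w+h\bar f$. Then $|H|\le CM(1+|\xi|)$, and Lemma~\ref{lem-shake} gives $H\ge-ChM\eta(1+|\xi|^4)$. We use the second bound on $\{|\xi|\le R\}$ and the first on its complement. By \eqref{P-bounds},
\begin{equation}\label{sign}
\int HP\gamma\ge-ChM\eta-CMe^{-R^2/4}.
\end{equation}
The operator $\sL$ preserves affine functions of $z$. For $j\ge1$ we have $(\sL^j\bar f)(x)=Df\cdot(D\beta)^{j-1}\beta$, evaluated at the base point. Consequently,
\[
\left|\int\bar fP_j\gamma\right|=h^j\bigl|(\sL^j\bar f)(x)\bigr|\le L(Lh)^j,
\]
and so $\bigl|\int\bar fP\gamma-f(t,x,v)\bigr|\le Ch$. Combine this with \eqref{expansion} and \eqref{sign}, note that $e^{-N}\le h\eta$ by \eqref{param}, and divide by $h$.
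\end{proof}

\begin{lem}[Consistency of the Euler step]\label{lem-euler}
In either case, if $\Lambda$ is admissible at $(t,x,v)$ and $0<k\le h$, then
\[
\left|\int(\cS_kw-w)\gamma-k\,\cI(w)\right|\le C\,\frac{k^2N^4}{\rho^2}\bigl(M\eta+g^+(t,x,\Lambda)\bigr).
\]
\end{lem}

\begin{proof}
The expression inside the absolute value is linear in $w$ and vanishes on affine functions. We may therefore replace $w$ by $\psi_0$. By \eqref{psi},
\begin{equation}\label{flat}
\int|\psi_0|\gamma=g+2\int\psi_0^-\gamma\le g^++CM\eta.
\end{equation}

For $|r|\le1/N$, let $\gamma_r^\zeta$ be the density of the image of $\gamma$ under the affine map in the second line of \eqref{normalized}. This map is invertible when $h_0$ is small. The function $\log\gamma_r^\zeta$ is a quadratic polynomial in $\xi$, and the first four $r$-derivatives of its coefficients are bounded by $C$. Since $\gamma_0^\zeta=\gamma$,
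\[
|\partial_r^4\gamma_r^\zeta|\le C(1+|\xi|^8)e^{C|\xi|^2/N}\gamma.
\]
On $\{|\xi|\le R\}$, the right-hand side is at most $CN^4\gamma$. Put $\Phi(r)=E\int\psi_0\gamma_r^\zeta$. Using \eqref{flat} on this ball and the last bound in \eqref{psi} outside it, we get
\[
|\Phi^{(4)}(r)|\le CN^4(g^++M\eta)+CMe^{-N}\le CN^4(g^++M\eta).
\]

The function $\Phi$ is even because $\zeta$ is symmetric. Testing \eqref{normalized} with smooth compactly supported functions shows that $E\,\partial_r^2\gamma_r^\zeta=2\rho\sL^*\gamma$ at $r=0$. Hence $\Phi''(0)=2\rho\,\cI(\psi_0)$. Taylor's formula at $r=\sqrt{k/\rho}$, which is at most $1/N$ by \eqref{param}, completes the proof.
\end{proof}

\begin{prop}\label{prop-step}
Let $0<k\le\min\{h,\rho^2N^{-4}\}$. In either case, if $\Lambda$ is admissible at $(t,x,v)$, then
\[
q(t,x,\Lambda)\le kf(t,x,v)+E\,q(t+k,X,F\Lambda F')+Ck\bigl(M\eta+g^+(t,x,\Lambda)\bigr).
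\]
Here, with all coefficients evaluated at $(t,x,v)$,
\begin{equation}\label{XF}
X=x+k\beta+\sqrt k\,\sigma\zeta,\qquad F=I+kD\beta+\sqrt k\sum_{i=1}^m\zeta^iD\sigma^i.
\end{equation}
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{generator}
\cI(w)+f(t,x,v)\ge-C(M\eta+g^+).
\end{equation}
In Case I this follows from Lemma~\ref{lem-exact}. In Case II, integrating Lemma~\ref{lem-shake} against $\gamma$ gives
\[
\int(\cS_\tau w-w)\gamma+\tau f(t,x,v)\ge-C\tau M\eta.
\]
Since $\tau\le h\le\rho^2N^{-4}$ in this case, Lemma~\ref{lem-euler} with step $\tau$ yields \eqref{generator}.

Next, Lemma~\ref{lem-euler} with step $k$ turns \eqref{generator} into
\[
q(t,x,\Lambda)\le kf(t,x,v)+\int(\cS_kw)\gamma+Ck(M\eta+g^+).
\]
Finally, $z+k\bar\beta(z)+\sqrt k\,\bar\sigma(z)\zeta=X+F(z-x)$. For fixed $\zeta$, this map sends the Gaussian law with mean $x$ and covariance $\Lambda$ to the one with mean $X$ and covariance $F\Lambda F'$. Hence $\int(\cS_kw)\gamma=E\,q(t+k,X,F\Lambda F')$.
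\end{proof}

\section{Error estimates}

\subsection{Comparison along a controlled trajectory}

\begin{prop}\label{prop-compare}
Suppose that $h/k\in\bN$ and $k\le\rho^2N^{-4}$. In either case,
\[
u(t,x)\le\widehat V_k(t,x)+CMN\eta,\qquad(t,x)\in\Pi_h\times\bR^d.
\]
\end{prop}

\begin{proof}
We may assume $t<T$. Put $t_j=t+jk$ and $n=(T-t)/k$. Let $(X_j)_{0\le j\le n}$ be a chain of Euler steps of length $k$ from $(t,x)$, with arbitrary adapted actions $\theta_j$. Write $f_j,a_j,F_j$ for the values of $f$, $a$ and the matrix in \eqref{XF} at $(t_j,X_j,\theta_j)$. Let $E_j$ denote conditional expectation given the first $j$ steps, and set
\[
g_*=(N+1)C_0M\eta.
\]

\textbf{Step 1. The adapted covariance.}
We construct covariances $\Lambda_j$, together with matrices $\Gamma_j$ which record the linearized flow since the last restart. For $j\ge1$, the inherited values are
\[
\Lambda_j^-=F_{j-1}\Lambda_{j-1}F_{j-1}',\qquad\Gamma_j^-=F_{j-1}\Gamma_{j-1}.
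\]
An index $j<n$ is a \emph{restart} if
\[
j=0,\qquad\text{or}\qquad|\Gamma_j^--I|>\tfrac14,\qquad\text{or}\qquad g(t_j,X_j,\Lambda_j^-)>g_*.
\]
At a restart put $(\Lambda_j^0,\Gamma_j)=(\eta^2I,I)$. Otherwise put $(\Lambda_j^0,\Gamma_j)=(\Lambda_j^-,\Gamma_j^-)$. Then define
\[
\Lambda_j=
\begin{cases}
\Lambda_j^0+\rho a_j,&\text{if }\rho\,\tr\bigl((\Lambda_j^0)^{-1}a_j\bigr)>d,\\
\Lambda_j^0,&\text{otherwise}.
\end{cases}
\]
We call the first alternative a \emph{widening}. Both alternatives give
\begin{equation}\label{trace}
\rho\,\tr(\Lambda_j^{-1}a_j)\le d,
\end{equation}
since $\Lambda_j\ge\rho a_j$ after a widening. By construction $|\Gamma_j-I|\le\frac14$. As $|F_j-I|\le C\sqrt h$, we also have $|\Gamma_j^--I|\le\frac12$. A \emph{block} consists of a restart and the following indices $j<n$ before the next restart.

\textbf{Step 2. Each block contains fewer than $N$ widenings.}
Within a block, the matrix $\Sigma_j=\Gamma_j^{-1}\Lambda_j(\Gamma_j^{-1})'$ changes only at widenings, and its value before the first of them is $\eta^2I$. Each widening adds to it a nonnegative matrix bounded by $2L^2\rho I$. It multiplies the determinant by
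\[
\det\bigl(I+\rho(\Lambda_j^0)^{-1}a_j\bigr)\ge1+\rho\,\tr\bigl((\Lambda_j^0)^{-1}a_j\bigr)\ge2.
\]
After $\nu$ widenings we thus have $2^\nu\eta^{2d}\le(\eta^2+2L^2\nu\rho)^d$. Since $2L^2\rho\le\eta$ and $\eta\ge h$, it follows that
\[
2^{\nu/d}\le1+\nu/h.
\]
This fails for $\nu=N$ and small $h$, because $2^{N/d}\ge h^{-2}$. Hence the count never reaches $N$, and
\[
\eta^2I\le\Sigma_j\le(\eta^2+2L^2N\rho)I\le\tfrac49\eta I.
\]
The singular values of $\Gamma_j$ and $\Gamma_j^-$ lie in $[\frac12,\frac32]$. Therefore $\Lambda_j^-$, $\Lambda_j^0$ and $\Lambda_j$ all lie between $\frac14\eta^2I$ and $\eta I$. Together with \eqref{trace}, this shows that $\Lambda_j$ is admissible at $(t_j,X_j,\theta_j)$.

\textbf{Step 3. The cost of changing the covariance.}
Write $Q_j,g_j$ for the values of $q,g$ at $(t_j,X_j,\Lambda_j)$, and $Q_j^-,g_j^-$ for their values at $(t_j,X_j,\Lambda_j^-)$. At $j=0$, put $Q_0^-=w(t,x)$ and $g_0^-=0$. Then $Q_j^--Q_j=g_j-g_j^-$. The restart rule and Lemma~\ref{lem-gap}(ii), (iii) give
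\begin{equation}\label{gap-bound}
g_j\le g_*+C_0M\eta\le2g_*.
\end{equation}

Consider the block which starts at $l$. By Step 2 and Lemma~\ref{lem-gap}(ii), (iii), the sum of $g_j-g_j^-$ over this block is at most $g_*-g_l^-$. This is negative if $g_l^->g_*$. In all cases it is at most $2g_*$, by Lemma~\ref{lem-gap}(i). Let $\nu_*$ be the number of indices $1\le j<n$ with $|\Gamma_j^--I|>\frac14$. We obtain
\[
\sum_{j<n}(Q_j^--Q_j)\le2g_*(1+\nu_*).
\]
Since $|E_j(F_j-I)|+E_j|F_j-I|^2\le Ck$, we have
\[
E_j|\Gamma_{j+1}^--I|^2\le|\Gamma_j-I|^2+Ck.
\]
The passage from $\Gamma_j^-$ to $\Gamma_j$ never increases the squared distance to $I$. At each index counted by $\nu_*$, it decreases that distance by at least $\frac1{16}$. Summation gives $E\nu_*\le16CT$, and hence
\begin{equation}\label{switch}
E\sum_{j<n}(Q_j^--Q_j)\le CMN\eta.
\end{equation}

\textbf{Step 4. Conclusion.}
Proposition~\ref{prop-step} and \eqref{gap-bound} give
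\[
Q_j\le kf_j+E_jQ_{j+1}^-+CkMN\eta,\qquad j<n.
\]
Summing over $j$ and using \eqref{switch}, we find
\[
u(t,x)\le Q_0^-\le E\Big[\sum_{j<n}kf_j+Q_n^-\Big]+CMN\eta.
\]
By Lemma~\ref{lem-gap}(i) and \eqref{w-u}, $Q_n^-\le G(X_n)+CM\eta$. Taking the infimum over the actions proves the proposition.
\end{proof}

\subsection{Orders of convergence}

\begin{thm}[Piecewise constant controls]\label{thm-policy}
Assume $(\cA1)$. There is $C=C(d,m,L,T)$ such that, for all $h\le1$ with $T/h\in\bN$,
\[
0\le V_h(t,x)-V(t,x)\le CMh\log^4(e/h),\qquad(t,x)\in\Pi_h\times\bR^d.
\]
\end{thm}

\begin{proof}
The first inequality holds by definition. For the second, take $\zeta$ to be a vector of random signs and work in Case I, where $N\eta=9L^2KN^4h$. For all sufficiently large $i$, Proposition~\ref{prop-compare} with $k=h/i$ gives
\[
V_h\le\widehat V_{h/i}+CMN^4h.
\]
Let $i\to\infty$ and use Lemma~\ref{lem-known}(i).
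\end{proof}

\begin{thm}[The semi-Lagrangian scheme]\label{thm-scheme}
Assume $(\cA1)$. For all $h\le1$ with $T/h\in\bN$,
\[
|\widehat V_h(t,x)-V(t,x)|\le CM\sqrt h\,\log^4(e/h),\qquad(t,x)\in\Pi_h\times\bR^d.
\]
\end{thm}

\begin{proof}
In Case II we have $h\le\rho^2N^{-4}$ and $N\eta\le CN^4\sqrt h$. Apply Proposition~\ref{prop-compare} with $(\tau,k)=(h,h/i)$, and again with $(\tau,k)=(h/i,h)$. This gives
\[
|\widehat V_h-\widehat V_{h/i}|\le CMN^4\sqrt h\quad\text{on }\Pi_h\times\bR^d,
\]
with $C$ independent of $i$. Let $i\to\infty$.
\end{proof}

Since both bounds are linear in $M$, they extend to less regular data.

\begin{cor}\label{cor-holder}
Let $0<\alpha\le1$. In place of $(\cA1)$(ii), assume that $D\beta,D\sigma,Df,DG$ are $\alpha$-H\"older in $x$ and that $\beta,\sigma,f$ are $\frac{1+\alpha}2$-H\"older in $t$, all with constant $L$. Then, on $\Pi_h\times\bR^d$,
\[
V_h-V\le C\bigl(h\log^4(e/h)\bigr)^{\frac{1+\alpha}2},\qquad|\widehat V_h-V|\le C\bigl(\sqrt h\,\log^4(e/h)\bigr)^{\frac{1+\alpha}2}.
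\]
\end{cor}

\begin{proof}
For $0<r\le1$, mollify the data with even kernels, at scale $r$ in $x$ and $r^2$ in $t$. The data change by at most $Cr^{1+\alpha}$ in the supremum norm. By Gronwall's inequality, so do $V$, $V_h$ and $\widehat V_h$. The mollified data satisfy $(\cA1)$ with the same $L$ and with $M=Cr^{\alpha-1}$. For small $h$, apply Theorem~\ref{thm-policy} with $r^2=h\log^4(e/h)$ and Theorem~\ref{thm-scheme} with $r^2=\sqrt h\log^4(e/h)$.
\end{proof}

\subsection{Optimality of the exponents}

\begin{prop}\label{prop-sharp}
\begin{enumerate}
\item[(i)] For each $0<\alpha\le1$, there are data as in Corollary~\ref{cor-holder} and $c_0>0$ such that $V_h(0,0)-V(0,0)\ge c_0h^{(1+\alpha)/2}$. For $\alpha=1$ the data are infinitely differentiable.
\item[(ii)] There are infinitely differentiable data satisfying $(\cA1)$ and $c_0>0$ such that $V(0,0)-\widehat V_h(0,0)\ge c_0\sqrt h$ for all small $h$.
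\end{enumerate}
\end{prop}

\begin{proof}
The constant $c_0>0$ may change from line to line.

\textbf{(i).} Take $d=m=1$, $U=[0,2\pi]$, $\beta=G=0$, $\sigma=1$ and $f=|\sin(x-v)|^{1+\alpha}$. The control $\theta=W$ modulo $2\pi$ shows that $V(0,0)=0$. Since $|\sin(y+z)|+|\sin(y-z)|\ge|\sin2z|$, we have
\[
E|\sin(y+W_r)|\ge\tfrac12E|\sin2W_r|\ge c_0\sqrt r,\qquad y\in\bR,\quad0\le r\le1.
\]
By Jensen's inequality, each interval of length $h$ with a constant control contributes at least $c_0h^{1+(1+\alpha)/2}$ to the expected cost. There are $T/h$ such intervals.

\textbf{(ii).} Take $d=m=2$, $U=\{-1,1\}$, $G=0$ and
\[
\beta=\begin{pmatrix}0\\-\sin x_1\end{pmatrix},\qquad
\sigma=\begin{pmatrix}1&1\\\cos x_1&\cos x_1\end{pmatrix},\qquad f=v\sin(x_2-\sin x_1).
\]
By It\^o's formula, the state started at the origin stays on the curve $x_2=\sin x_1$. Thus $V(0,0)=0$.

Let $(Y_j,Z_j)$ be the Euler chain started at the origin, and put $\Delta_j=Z_j-\sin Y_j$. Then
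\[
\widehat V_h(0,0)=-h\sum_{j<T/h}E|\sin\Delta_j|.
\]
Let $\chi=\zeta^1+\zeta^2$ be the noise of the step from $j$ to $j+1$. Taylor's formula gives
\[
\Delta_{j+1}-\Delta_j=\tfrac h2(\chi^2-2)\sin Y_j+\tfrac16h^{3/2}\chi^3\cos Y_j+O(h^2).
\]
The first two terms are the increments of a martingale $S$ with $S_0=0$, and $\Delta_j=S_j+O(h)$. These increments are $O(h)$, so $ES_j^4\le Ch^2$. Their conditional variance is at least $h^2\sin^2Y_j$, because $\chi$ is symmetric and $\operatorname{Var}(\chi^2)\ge4$. For small $h$,
\[
E\sin^2Y_j=\tfrac12\Bigl(1-\bigl(E\cos(2\sqrt h\,\chi)\bigr)^j\Bigr)\ge\tfrac12(1-e^{-jh}).
\]
Hence $ES_j^2\ge c_0h$ when $jh\ge T/2$. For these $j$, H\"older's inequality gives
\[
E|S_j|\ge(ES_j^2)^{3/2}(ES_j^4)^{-1/2}\ge c_0\sqrt h.
\]
The assertion follows from $|\sin\Delta_j|\ge|\Delta_j|-\Delta_j^2$.
\end{proof}

\appendix
\section{The Euler--Maclaurin formula}

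The Bernoulli polynomials satisfy $B_0=1$, $\frac{d}{dr}B_j=jB_{j-1}$, $B_1(1)=B_1(0)+1$, and $B_j(1)=B_j(0)$ for $j\ne1$. Their Fourier series give $|B_j|\le j!$ on $[0,1]$.

\begin{lem}\label{lem-EM}
For $N\ge1$ and $\Psi\in C^{N+1}([0,1])$,
\[
\left|\Psi^{(1)}(0)-\sum_{j=0}^N\frac{B_j(0)}{j!}\bigl(\Psi^{(j)}(1)-\Psi^{(j)}(0)\bigr)\right|\le\max_{[0,1]}|\Psi^{(N+1)}|.
\]
\end{lem}

\begin{proof}
Put $I_j=\frac1{j!}\int_0^1B_j(1-r)\Psi^{(j+1)}(r)\,dr$. Then $I_0=\Psi(1)-\Psi(0)$, and integration by parts gives
\[
I_j-I_{j-1}=\frac{B_j(0)\Psi^{(j)}(1)-B_j(1)\Psi^{(j)}(0)}{j!},\qquad j\ge1.
\]
Summing over $j$ shows that the expression inside the absolute value equals $-I_N$.
\end{proof}

\end{document}
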